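\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\1}{\mathbf{1}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[An $h$-principle for ancient solutions]{An $h$-principle for the ancient solutions of the energy-critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an $h$-principle for the energy-critical heat equation in $\Rn$, $n\ge7$. Every nonnegative supersolution is a limit of smooth positive ancient solutions, which are eternal if the supersolution is. Without the sign condition, every function is a limit of eternal solutions. The time slices of positive ancient solutions are dense in the positive cone of the energy space. All these solutions split into finitely many Talenti bubbles as $t\to-\infty$. We also show that the ancient bubble towers of Sun, Wei and Zhang can be chosen to be eternal, and can be chosen to blow up.
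\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation}
We are concerned with the \emph{ancient solutions} of
\begin{equation}\label{eq}
u_t=\Delta u+|u|^{p-1}u\quad\text{in }\Rn\times(-\infty,T),
\end{equation}
where $T\le+\infty$ and, unless stated otherwise, $p=p_S:=\frac{n+2}{n-2}$. A solution always means a classical solution that is bounded on compact time intervals. It is \emph{eternal} if $T=+\infty$. Ancient solutions arise as blow-up limits, so any constraint on them leads to a priori information on general solutions. Below the critical exponent the positive ones are completely known, by combining the theorem of Merle and Zaag with the universal bounds of Pol\'a\v cik--Quittner--Souplet and Quittner.

\begin{theorem}[\cite{MZ,PQS,Q}]\label{thm:sub}
If $1<p<p_S$, every positive solution of \eqref{eq} equals $((p-1)(T^*-t))^{-1/(p-1)}$ for some finite $T^*\ge T$.
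\end{theorem}

For $p=p_S$ the positive steady states are the Aubin--Talenti bubbles \cite{CGS}
\[
U_{\lambda,\xi}(x)=\lambda^{-\frac{n-2}2}U\Big(\frac{x-\xi}\lambda\Big),\qquad U(y)=\alpha_n(1+|y|^2)^{-\frac{n-2}2},\quad\alpha_n=[n(n-2)]^{\frac{n-2}4}.
\]
When $n\ge7$, Collot, Merle and Rapha\"el \cite{CMR} proved that, up to symmetries, exactly two nonstationary ancient solutions stay close to this family in $\dot H^1$. One of them blows up and the other dissipates. Radial ancient solutions for $p\ge p_S$ are studied in \cite{FY,PQ}. Sun, Wei and Zhang found ancient solutions with any number of bubbles.

\begin{theorem}[\cite{SWZ}]\label{thm:SWZ}
For $n\ge7$ and $k\ge2$ there are $t_0<0$, $\epsilon>0$ and a positive radial solution $u^*$ on $\Rn\times(-\infty,t_0]$ such that, uniformly in $x$,
\begin{equation}\label{tower}
u^*=(1+O(|t|^{-\epsilon}))\sum_{j=1}^kU_{\mu_j(t),0},\qquad \mu_1(t)\to1,\quad \mu_j(t)\approx|t|^{\frac12-\frac12(\frac{n-2}{n-6})^{j-1}}.
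\end{equation}
\end{theorem}

They asked whether such a solution is eternal or blows up. In the forward direction, multi-bubble solutions were constructed in \cite{CDM,DMW}, and Kim and Merle \cite{KM} proved rigidity theorems for their rates. Wang and Wei \cite{WW} proved that for $n\ge7$ a nonnegative solution can blow up only with the type I rate $\|u(t)\|_\infty\le C(T-t)^{-1/(p-1)}$.

These results suggest that positive ancient solutions are still exceptional at $p=p_S$, and that Theorem \ref{thm:sub} has a critical counterpart with a longer list. We show that the opposite is true. The only constraint on positive ancient solutions that survives $L^1_{loc}$ limits is the one given by Fatou's lemma.

A \emph{supersolution} is a function $0\le v\in L^p_{loc}$ with $v_t-\Delta v\ge v^p$ in the sense of distributions. An ancient solution $u$ is a \emph{multi-bubble solution} if there are signs $\iota_i$ and distinct points $x_i$, $1\le i\le N$, such that, as $t\to-\infty$,
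\begin{equation}\label{multi}
\Big\|u(t)-\sum_{i=1}^N\iota_iU_{\lambda_i(t),\xi_i(t)}\Big\|_{\dot H^1}\to0,\qquad\lambda_i(t)\approx|t|^{-\frac1{n-4}},\qquad\xi_i(t)\to x_i .
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\ge7$ and $1\le q<p$.
\begin{enumerate}
\item Let $T\le+\infty$. The closure in $L^q_{loc}(\Rn\times(-\infty,T))$ of the set of positive solutions of \eqref{eq} is the set of all supersolutions. The positive multi-bubble solutions have the same closure.
\item The eternal multi-bubble solutions, with no condition on the sign, are dense in $L^q_{loc}(\mathbb R^{n+1})$.
\end{enumerate}
\end{theorem}

The range of $q$ is optimal, since a limit in $L^p_{loc}$ solves the equation. Among the limits of positive eternal solutions are $\frac12U$, and every positive global solution of the Cauchy problem extended by zero to negative times. At a fixed time the approximation can be made strong.

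\begin{theorem}\label{thm:dense}
Let $n\ge7$, $u_0\in C_c^\infty(\Rn)$ and $\epsilon>0$. There is a multi-bubble solution $u$ on $\Rn\times(-\infty,0]$ with
\[
\|u(0)-u_0\|_{H^1}+\|u(0)-u_0\|_{L^\infty}<\epsilon .
\]
If $u_0\ge0$, then $u$ can be chosen positive.
\end{theorem}

Thus the data that have a positive backward continuation for all time, bounded in $\dot H^1$, are dense in the positive cone of $\dot H^1$. Every forward behavior that is stable under perturbation of the data occurs for some ancient solution. For the towers themselves, both alternatives in the question of \cite{SWZ} occur.

\begin{theorem}\label{thm:tower}
Let $u^*$ be as in Theorem \ref{thm:SWZ}. There are $c>0$ and positive radial ancient solutions $u^\pm$ with
\[
|u^\pm-u^*|+|\nabla(u^\pm-u^*)|\le e^{ct}U\quad\text{for very negative }t,
\]
so that both satisfy \eqref{tower}, with the following properties. The solution $u^-$ is eternal and tends to zero uniformly as $t\to+\infty$. The solution $u^+$ blows up in finite time with the type I rate.
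\end{theorem}

Theorem \ref{thm:main} is an $h$-principle in the sense familiar from the Euler equations \cite{DS}: exact solutions are dense among the solutions of a relaxed problem. Here the equation is scalar and parabolic, the solutions are classical, and convex integration is not used. Theorem \ref{thm:dense} is an analogue of the Bardos--Tartar conjecture for the Navier--Stokes equations \cite{BT}; see \cite{CFKM} and the recent paper \cite{BLT}. Its positive version is false for $p<p_S$ by Theorem \ref{thm:sub}.

We do not treat $n\le6$. Formally, a bubble in a background of unit size grows according to $\dot\lambda\approx\lambda^{(n-4)/2}$, so for $n\le5$ it cannot stay small for a unit of time. We expect Theorem \ref{thm:main}(1) to fail in those dimensions, but we do not prove this.

\subsection{Sketch of the proof}
Seen from far away, a bubble of scale $\ve$ is a point source of heat with strength $\ve^{\frac{n-2}2}\int U^p$. A cloud of about $\ve^{-\frac{n-2}2}$ bubbles therefore adds a term $f$ to the equation, much as small holes do in the work of Cioranescu and Murat \cite{CM}. To obtain an arbitrary $f(x,t)$ we must switch each source on and off at prescribed times, although the solution is smooth and has been evolving freely since $t=-\infty$.

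To switch a bubble off at time $T_i$, we prescribe a small negative value of its unstable mode at $T_i$. An explicit supersolution then shows that it disappears almost at once. To switch a bubble on at time $s$, we place a partner at a distance $\ell\approx\ve^{\frac{n-4}{n-2}}$. The two bubbles make each other grow, following the interaction law known from \cite{CDM,KM}. We choose $\ell$ so that they are negligible until just before $s$ and reach the scale $\ve$ at time $s$. At that moment we switch the partner off, and the remaining bubble stops growing.

We realize this picture by the inner-outer gluing method of \cite{CDM,DDW}, which is also used in \cite{SWZ}. The estimates have to be uniform in the number of bubbles. For this reason we split the source $|u|^{p-1}u$ in space, and take as the $i$-th inner solution the whole heat potential of the $i$-th piece.

Section \ref{sec:ansatz} describes the cloud of bubbles and Section \ref{sec:system} sets up the gluing system. Section \ref{sec:linear} treats the linear inner problem and the outer problem, and Section \ref{sec:orth} the equations for the parameters. Theorems \ref{thm:main} and \ref{thm:dense} are proved in Section \ref{sec:fixed}. The proof of Theorem \ref{thm:tower} is independent and is given in the appendix.

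\subsection{Notations}
From now on $n\ge7$ and $m=\frac{n-2}2\ge\frac52$. Thus $mp=m+2$ and $1<p<2$. We write $\jb y=(1+|y|^2)^{1/2}$, $\|h\|_\alpha=\sup\jb y^\alpha|h(y)|$ and
\[
Y=\jb y^{-m},\quad\text{so that}\quad U=\alpha_nY^2,\quad Y^p=\jb y^{-m-2}\in L^2 .
\]
A direct computation gives, for $0<\alpha<2m$,
\begin{equation}\label{barrier}
-\Delta\jb y^{-\alpha}\ge\alpha(2m-\alpha)\jb y^{-\alpha-2};\qquad\text{in particular}\quad-\Delta Y\ge m^2Y^p .
\end{equation}

Let $L=\Delta+pU^{p-1}$, $D_k=\partial_{y_k}$ for $1\le k\le n$, $D_{n+1}=m+y\cdot\nabla$, and $Z_k=D_kU$. The kernel of $L$ in $L^2$ is spanned by $Z_1,\dots,Z_{n+1}$. There is one positive eigenvalue $e_0$, with a positive, exponentially decaying, $L^2$-normalized eigenfunction $Z_0$, and $L\le0$ on $Z_0^\perp$; see \cite[Section 2]{CMR}. The functions $Z_0,\dots,Z_{n+1}$ are orthogonal and satisfy $|Z_k|+\jb y|\nabla Z_k|\le CU$. Since $YU\in L^1$, the pairings $(\phi,Z_k)$ and $(D_j\phi,Z_k):=(\phi,D_j^*Z_k)$ are bounded by $C\|\phi\|_m$. We set
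\[
Ph=h-\sum_{k=0}^{n+1}\|Z_k\|_{L^2}^{-2}(h,Z_k)Z_k,\qquad M=\int U^p,\qquad c_*=m\alpha_nM\|Z_{n+1}\|_{L^2}^{-2}.
\]
By scaling and parity,
\begin{equation}\label{proj}
(pU^{p-1},Z_{n+1})=-mM,\qquad(U^{p-1},Z_k)=0\quad(1\le k\le n).
\end{equation}

Let $\TT[G](t)=\int_{-\infty}^te^{(t-s)\Delta}G(s)\,ds$. We use three standard facts.
\begin{itemize}
\item[(T1)] If $|G(x,s)|\le G_0(x)$ for $s\le t$, then $|\TT[G](t)|\le(-\Delta)^{-1}G_0$.
\item[(T2)] If $\Phi\ge0$ and $\Phi_t-\Delta\Phi\ge G\ge0$, then $\TT[G]\le\Phi$.
\item[(T3)] If $w_t-\Delta w=G$, $\TT[|G|]<\infty$ and $|w|\le C|x-x_0|^{-m}$, then $w=\TT[G]$.
\end{itemize}

\section{A first approximation by pairs of bubbles}\label{sec:ansatz}

Both main theorems follow from the next statement, which says that a source term can always be removed.

\begin{prop}\label{prop}
Let $V$ be bounded and continuous on $\Rn\times(-\infty,0]$ and vanish for $t\le t_*$. Suppose that $f:=V_t-\Delta V-|V|^{p-1}V$ is continuous, with compact support in $\{t<t_1\}$ for some $t_1<0$. Given $1\le q<p$ and $\delta_0>0$, there is a multi-bubble solution $u$ on $\Rn\times(-\infty,0]$ with
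\[
\sup_{t\le0,\ z\in\Rn}\|u(t)-V(t)\|_{L^q(B(z,1))}+\|u(0)-V(0)\|_{m+2}+\|\nabla u(0)-\nabla V(0)\|_{m+2}\le\delta_0 .
\]
If $f\ge0$, then $u$ can be chosen positive.
\end{prop}

We fix $V$ until this proposition is proved. Put $g(u)=u_+^p$ if $f\ge0$, and $g(u)=|u|^{p-1}u$ otherwise. In the first case $V\ge0$, so in both cases $V=\TT[f]+\TT[g(V)]$. For $t\le0$ define the weights
\[
\omega(t)=(1-t)^{-\frac1{2m-2}},\qquad\Theta(x,t)=\omega^me^{K(t-t_*)_+}\jb x^{-m-2},\qquad K=8\|V\|_{L^\infty}^{p-1}.
\]
Both increase with $t$. The function $V$ solves a heat equation with bounded potential and compactly supported source, so it has Gaussian decay. Hence
\begin{equation}\label{Vbound}
|V|+\TT[|V|^p]\le C\omega^m\jb x^{-2m}\le C\Theta .
\end{equation}
By \eqref{barrier}, $(\partial_t-\Delta)\Theta\ge(K\1_{\{t>t_*\}}+2\jb x^{-2})\Theta$. Also $\Theta^{p-1}\le C\jb x^{-2}$. So by (T2), every small $\delta>0$ satisfies $3\delta\Theta\le1$ and
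\begin{equation}\label{Theta}
\TT\big[4\delta|V|^{p-1}\Theta+16(\delta\Theta)^p\big]\le\tfrac\delta2\Theta .
\end{equation}
We fix such a $\delta$. It will be chosen in terms of $\delta_0$ at the end.

\begin{lemma}\label{lem:F}
There are $H,\gamma>0$, $J\ge1$, and for $1\le\nu\le J$ dyadic cubes $Q_\nu$, signs $\iota^\nu$ and times $s^\nu<T^\nu<t_1$, such that the functions
\[
\mu^\nu(t)=\big(1+(2m-2)\gamma(s^\nu-t)_+\big)^{-\frac1{2m-2}},\qquad
F=H\sum_\nu\iota^\nu\1_{Q_\nu}(\mu^\nu)^m\big(\1_{\{t\le s^\nu\}}+\1_{\{t\le T^\nu\}}\big)
\]
satisfy $|\TT[F-f]|\le\frac\delta2\Theta$. If $f\ge0$, all the signs are positive.
\end{lemma}

\begin{proof}
Divide space-time into small boxes, and round $f$ on each box to an integer multiple of a small number $H$. Listing boxes with repetitions, we approximate $f$ uniformly by $f_*=H\sum\iota^\nu\1_{Q_\nu\times(s^\nu,T^\nu]}$, with support in a fixed compact subset of $\{t<t_1\}$. We may assume $J\ge1$. By (T1) we can arrange $|\TT[f_*-f]|\le\frac\delta4\Theta$.

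It remains to estimate $F-f_*=2H\sum\iota^\nu\1_{Q_\nu}(\mu^\nu)^m\1_{\{t\le s^\nu\}}$. As $\gamma\to\infty$ we have $\mu^\nu/\omega\to0$ uniformly for $t\le s^\nu-\gamma^{-1/2}$, and $\mu^\nu\le1$ on the remaining interval of length $\gamma^{-1/2}$. Thus $|\TT[F-f_*]|\le o(1)\omega^m\jb x^{-2m}$, and we take $\gamma$ large.
\end{proof}

These data are now fixed. The last parameter is a dyadic number $d\to0$. \emph{The constants in $\lesssim$, $\approx$, $O(\cdot)$ may depend on the fixed data. They do not depend on $d$, on $(x,t)$, on the index of a bubble or on the unknowns below.} The same uniformity holds for $o(1)$, and all statements are made for small $d$. Define $\ve,\ell,\rho_0,\rho,\Pi$ by
\[
M\ve^m=Hd^n,\qquad\gamma\ell^{2m}=c_*\ve^{2m-2},\qquad\rho_0=\frac\ve\ell,\qquad\rho(t)=\rho_0\omega(t),\qquad\Pi(t)=\frac{(\ve\omega)^m}{\ell^{2m}} .
\]
Here $\Pi$ is the size of a bubble at the position of its partner. We have
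\begin{equation}\label{scales}
\ve\approx\rho_0^m,\qquad\ell\approx\rho_0^{m-1}=o(d),\qquad\omega^m\approx\rho_0^{m(m-2)}\Pi\le\rho_0^{5/4}\Pi,
\end{equation}
where we used $d\approx\rho_0^{m^2/n}$ and $m\ge\frac52$.

For each $\nu$ and each dyadic cube $z+[0,d)^n\subset Q_\nu$ we introduce a \emph{pair} of bubbles. The \emph{carrier} sits at $z+\frac{\nu d}{J+1}\mathbf e_1$ and has final time $T^\nu$. The \emph{trigger} sits at $z+\frac{\nu d}{J+1}\mathbf e_1+\ell\mathbf e_2$ and has final time $s^\nu$. We number all bubbles by $i=1,\dots,N$, where $N\approx\ve^{-m}$. The bubble $i$ has a site $x_i$, a final time $T_i$, a cube $\mathcal Q_i$ of side $d$ and a partner $i'$. It inherits $\iota_i=\iota^\nu$, $s_i=s^\nu$ and $\mu_{0i}=\mu^\nu\approx\omega$ from its family. Then
\begin{equation}\label{Fi}
F=\sum_i\iota_iF_i,\qquad F_i:=H\mu_{0i}^m\1_{\mathcal Q_i}\1_{\{t\le T_i\}},\qquad\int F_i\,dx=M(\ve\mu_{0i})^m\1_{\{t\le T_i\}} .
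\end{equation}

Sites of different pairs are at distance at least $3cd$, for a fixed $c>0$. Write $r_j=|x-x_j|$. At most two sites have $r_j<cd$. Since $\ve^m\approx d^n$, comparison with an integral gives
\begin{equation}\label{sums}
\sum_{r_j\ge cd}\ve^mr_j^{-2m}\lesssim\jb x^{-2m},\qquad\sum_{cd\le r_j\le r}\ve^mr_j^{-2m}\lesssim r^2 .
\end{equation}
Finally we put
\begin{gather*}
B_i=B(x_i,\ell/4),\qquad\Omega=\Rn\setminus\bigcup_iB_i,\qquad\Gamma(x,t)=(\ve\omega)^m\big(\ell+\min_jr_j\big)^{-2m}\le\Pi,\\
E=\bigcup_i(T_i,T_i+\rho_0),\qquad\sigma(t)=\rho_0+\1_E(t).
\end{gather*}
The set $E$ consists of the times at which some bubble is disappearing. It lies in a fixed compact interval, and $|E|\le2J\rho_0$.

\section{The inner-outer gluing system}\label{sec:system}

We look for $u=\psi+\sum_i\iota_iw_i$, where
\begin{align}
&\partial_tw_i=\Delta w_i+G_i,\qquad G_i:=\1_{B_i}\,g(w_i+b_i),\quad b_i:=w_{i'}+\beta_i,\label{inner}\\
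&\psi=\TT\Big[\1_\Omega\,g\Big(\psi+\sum_j\iota_j\TT[G_j]\Big)\Big],\label{outer}\\
&\beta_i=\iota_i\Big(\psi+\sum_{j\ne i,i'}\iota_j\TT[G_j]\Big)\quad\text{in }\overline B_i .\label{beta}
\end{align}
The inner equation \eqref{inner} is posed on all of $\Rn\times(-\infty,0]$. We write
\[
w_i=\lambda_i^{-m}v_i(y,t),\quad G_i=\lambda_i^{-m-2}\hat G_i(y,t),\quad y=\frac{x-\xi_i(t)}{\lambda_i(t)},\quad\lambda_i=\ve\mu_i,\quad U_i=U_{\lambda_i,\xi_i},
\]
and keep $\mu_i,\xi_i$ constant for $t\ge T_i$. For these times \eqref{inner} reads
\begin{equation}\label{dead}
\lambda_i^2\partial_tv_i=\Delta v_i+\hat G_i .
\end{equation}
For $t\le T_i$ let $\phi_i=v_i-U$ and $a_i=(\lambda_i\dot\xi_i,\lambda_i\dot\lambda_i)\in\mathbb R^{n+1}$. Then \eqref{inner} reads
\[
\lambda_i^2\partial_t\phi_i=L\phi_i+a_i\cdot D\phi_i+h_i+\sum_{k=1}^{n+1}a_{ik}Z_k,\qquad h_i:=\hat G_i-U^p-pU^{p-1}\phi_i .
\]
Put $\eta_i=(\phi_i,Z_0)$ and $c_{ik}=\|Z_k\|_{L^2}^{-2}(a_i\cdot D\phi_i+h_i,Z_k)$. The last equation holds if $\phi_i=\phi_i^\perp+\eta_iZ_0$ and
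\begin{align}
\lambda_i^2\partial_t\phi_i^\perp&=L\phi_i^\perp+P\big(a_i\cdot D\phi_i^\perp+h_i+\eta_i\,a_i\cdot DZ_0\big),\qquad P\phi_i^\perp=\phi_i^\perp,\label{perp}\\
\lambda_i^2\dot\eta_i&=e_0\eta_i+c_{i0},\qquad\eta_i(T_i)=-\kappa_i:=-\frac{\rho(T_i)^{m+1}}{2\|Z_0\|_m},\label{unstable}\\
a_{ik}&=-c_{ik},\qquad1\le k\le n+1.\label{orth}
\end{align}
The final condition in \eqref{unstable} is the one that switches the bubble off. The barrier for $t\ge T_i$ will be
\[
S_i(y,t)=(1-\theta)\Big(1-\frac{t-T_i}{\rho_0}\Big)_+U+\theta Y,\qquad\theta=\rho_0^{m+5/4}.
\]

Let $\B$ be the set of all families $((\mu_i,\xi_i,v_i,\beta_i)_{i\le N},\psi)$ of continuous functions, defined for $t\le0$, such that $\mu_i,\xi_i$ are Lipschitz and constant on $[T_i,0]$, and
\begin{align}
&|\mu_i-\mu_{0i}|+\ve^{-1}|\xi_i-x_i|\le\rho_0^{1/2}\mu_{0i},\qquad|\dot\mu_i|+\ve^{-1}|\dot\xi_i|\le\rho_0^{-1}\omega^{2m-1},\label{B1}\\
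&|v_i-U|\le\rho^{m+1}Y\ \text{ for }t\le T_i,\qquad|v_i|\le S_i\ \text{ for }t\ge T_i,\label{B2}\\
&|\psi-\TT[g(V)]|\le\delta\Theta+\rho_0^{3/2}\Gamma,\qquad|\beta_i|\le\rho_0\Pi\ \text{ in }\overline B_i .\label{B3}
\end{align}
This set is convex, and closed under locally uniform convergence. It is nonempty: for \eqref{B2}, take $v_i=(1-\theta(\omega/\omega(T_i))^{m+1})U$ before $T_i$ and $v_i=S_i-\theta Y$ afterwards. Note that $\rho\approx\rho_0$ for $t\ge T_i$, and that \eqref{B1} gives
\begin{equation}\label{abound}
|\xi_i-x_i|\le\lambda_i\approx\ve\omega,\qquad\lambda_i^m\Pi\approx\rho^{2m},\qquad|a_i|\lesssim\rho_0^{-1}\rho^{2m}.
\end{equation}
Every element of $\B$ determines $w_i,b_i,G_i,h_i,\eta_i,c_{ik}$ by the formulas above. We now estimate these quantities.

\begin{lemma}\label{lem:G}
In $B_i$ we have $|w_i|\lesssim U_i$ and $|b_i|\lesssim\Pi\lesssim U_i$. Moreover,
\begin{gather}
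\int|G_i|\,dx\lesssim(\ve\omega)^m,\qquad\TT[|G_i|]\lesssim(\ve\omega)^mr_i^{-2m},\label{G1}\\
\Big|\int(G_i-F_i)\,dx\Big|\lesssim(\rho_0^{1/2}+\1_E)(\ve\omega)^m .\label{G2}
\end{gather}
\end{lemma}

\begin{proof}
In $B_i\cup B_{i'}$ we have $\jb y\lesssim\rho^{-1}$, hence $\rho^mY\lesssim U$. By \eqref{B2}, in this set $|w_i|\lesssim U_i$ at all times, and
\begin{equation}\label{wi}
|w_i-U_i|\lesssim\rho U_i\ \text{ for }t\le T_i,\qquad|w_i|\lesssim\rho U_i\ \text{ for }t\ge T_i+\rho_0 .
\end{equation}
Since $U_{i'}\approx\Pi\lesssim U_i$ in $B_i$, the first assertions follow, and $|G_i|\lesssim U_i^p$. For $s\le t$ and $\lambda=\ve\omega(t)$ we therefore have
\[
|G_i(x,s)|\lesssim\Big(\frac{\lambda}{r_i(\lambda+r_i)}\Big)^{m+2}.
\]
The right side is radial about $x_i$ and has integral $C\lambda^m$. So \eqref{G1} follows from (T1) and Newton's theorem.

If $t\notin E$, then \eqref{wi} gives $|G_i-U_i^p\1_{\{t\le T_i\}}|\lesssim U_i^{p-1}(\rho U_i+\Pi)$ in $B_i$. Furthermore
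\[
\int U_i^p=M\lambda_i^m,\qquad\int_{B_i}\Pi\,U_i^{p-1}+\int_{\Rn\setminus B_i}U_i^p\lesssim\rho^2\lambda_i^m .
\]
With \eqref{Fi} and \eqref{B1} this proves \eqref{G2} for $t\notin E$. For $t\in E$ use \eqref{G1}.
\end{proof}

\begin{lemma}\label{lem:h}
For $t\le T_i$ we have $\|h_i\|_{m+2}\lesssim\rho^{m+2}$, $|c_{i0}|\lesssim\rho^{2m}$, $|c_{ik}|\lesssim\sigma\rho^{2m}$ for $1\le k\le n$, and
\begin{equation}\label{Ri}
-c_{i,n+1}=\ve^2\big(\gamma(\mu_i\mu_{i'})^m\1_{\{t\le s_i\}}+R_i\big)\qquad\text{with}\quad|R_i|\lesssim\sigma\omega^{2m}.
\end{equation}
\end{lemma}

\begin{proof}
For $x\in B_i$ we have $|x-\xi_{i'}|\ge\ell/2$ and $|x-\xi_{i'}|=\ell(1+O(\rho\jb y))$. If $t\le s_i$, then $t\le T_{i'}$. If $s_i<t\le T_i$, then $i$ is a carrier and $T_{i'}=s_i$. In both cases \eqref{wi} for $i'$ and \eqref{B3} give
\begin{equation}\label{bi}
b_i=\alpha_n\lambda_{i'}^m\ell^{-2m}\1_{\{t\le s_i\}}+O(\sigma\jb y\Pi)\quad\text{in }B_i .
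\end{equation}
Since $p<2$, we have $|g(U+z)-U^p-pU^{p-1}z|\le CU^{p-2}z^2$ for all real $z$. Hence for $x\in B_i$,
\[
h_i=pU^{p-1}\Big[\lambda_i^mb_i+O\big(\rho^{2m+2}+\rho^{2m}(\rho\jb y)^{2m}\big)\Big].
\]
In particular $|h_i|\lesssim\rho^{2m}\jb y^{-4}\lesssim\rho^{m+2}Y^p$ there. For $x\notin B_i$ we have $\rho\jb y\gtrsim1$ and $|h_i|\lesssim U^{p-1}(U+\rho^{m+1}Y)$. This is bounded both by $C\rho^{m+2}Y^p$ and by $C\rho^{2m}U^{p-1}$. We have proved the bound on $\|h_i\|_{m+2}$. Using \eqref{bi}, we have also shown that in all of $\Rn$
\[
h_i=pU^{p-1}\Big[\alpha_n(\lambda_i\lambda_{i'})^m\ell^{-2m}\1_{\{t\le s_i\}}+O(\sigma\rho^{2m}\jb y)\Big].
\]
The function $\jb yU^{p-1}Z_k$ is integrable, and $|(a_i\cdot D\phi_i,Z_k)|\lesssim\rho_0^m\rho^{2m}$ by \eqref{abound}. We conclude by \eqref{proj} and the identity $c_*\rho_0^{2m}=\gamma\ve^2$.
\end{proof}

\section{The linear estimates}\label{sec:linear}

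\subsection{The linear inner problem}
The next lemma is proved by a blow-up argument of the kind used in \cite{DDW,WZZ}. The scale-invariant weight $Y$ allows us to work in the whole space and to keep the drift in the operator.

\begin{lemma}\label{lem:linear}
There are $a_*,C>0$, depending only on $n$, with the following property. Let $\lambda:(-\infty,T]\to(0,1]$ and $\xi:(-\infty,T]\to\Rn$ be locally Lipschitz, with $|\xi-x_0|\le\lambda$ for some point $x_0$. Suppose that $a=(\lambda\dot\xi,\lambda\dot\lambda)$ satisfies $|a|\le a_*$, and that $\sup_t\|h(t)\|_{m+2}<\infty$. Then the problem
\[
\lambda^2\phi_t=L\phi+P(a\cdot D\phi+h),\qquad P\phi=\phi,\qquad\sup_{t\le T}\|\phi(t)\|_m<\infty
\]
has exactly one continuous distributional solution, and $\|\phi(t)\|_m\le C\sup_{s\le t}\|h(s)\|_{m+2}$.
\end{lemma}

\begin{proof}
We first prove the estimate for any solution, which also gives uniqueness. Let $A=\sup_t\|\phi\|_m$, $B=\sup_t\|h\|_{m+2}$ and $A_R=\sup_{t,\,|y|\le R}|\phi|$. It suffices to show $A\le CB$, since we may decrease $T$. The function $\varphi=\lambda^{-m}\phi((x-\xi)/\lambda,t)$ satisfies, for every $R\ge1$,
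\[
|\varphi_t-\Delta\varphi|\le C\big((R^{-2}+a_*)A+R^mA_R+B\big)\lambda^{-m-2}Y^p .
\]
The function $\Phi=(\lambda^2+|x-x_0|^2)^{-m/2}$ is comparable to $\lambda^{-m}Y$, and by \eqref{barrier} it satisfies $\Phi_t-\Delta\Phi\ge(m^2-ma_*)\Phi^p$. We apply (T2) and (T3). For a fixed large $R$ and all small $a_*$ we obtain
\[
A\le C(A_R+B).
\]

Suppose that the estimate fails for every choice of $a_*$ and $C$. Then there is a sequence of solutions with $\sup|a|\to0$, $A=1$ and $B\to0$, along which $A_R$ stays away from zero. Use the time $\tau$ given by $d\tau=\lambda^{-2}dt$, which ranges over a half-line. After translations in $\tau$, parabolic estimates give a limit $\phi\not\equiv0$ with
\[
\phi_\tau=L\phi\quad\text{for }\tau\le0,\qquad|\phi|\le Y,\qquad P\phi=\phi .
\]
The last identity passes to the limit because $YU\in L^1$. Scaled interior estimates give $|\phi_\tau|\le CY^p$. So $\phi_\tau$ is a solution that is bounded in $L^2$ and orthogonal to every $Z_k$. Since $L\le0$ on $Z_0^\perp$,
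\[
\|L\phi_\tau(\tau)\|_{L^2}=\|Le^{sL}\phi_\tau(\tau-s)\|_{L^2}\le C/s\quad\text{for all }s>0 .
\]
Thus $\phi_\tau$ belongs to the kernel of $L$, and so $\phi_\tau=0$. Then $\phi=(-\Delta)^{-1}(pU^{p-1}\phi)=O(Y^p)$ also belongs to the $L^2$ kernel. Hence $\phi=0$, a contradiction.

For existence, solve the equation with zero data at a time $t_0$. In the variable $x$ it is the heat equation perturbed by an operator that is bounded for the norm $\|\cdot\|_m$, so this is possible. Testing with $Z_k$ gives $\lambda^2\frac d{dt}(\phi,Z_k)=e_0\delta_{k0}(\phi,Z_k)$, whence $P\phi=\phi$. Extend $\phi$ and $h$ by zero to $t<t_0$, apply the estimate, and let $t_0\to-\infty$.
\end{proof}

\subsection{The outer problem}
The following lemma replaces the cloud of bubbles by the source $F$.

\begin{lemma}\label{lem:hom}
For every element of $\B$,
\[
\Big|\sum_j\iota_j\TT[G_j]-\TT[F]\Big|\le C\Gamma+o(1)\,\omega^m\jb x^{-2m}\quad\text{in }\Omega\times(-\infty,0].
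\]
\end{lemma}

\begin{proof}
Fix $r\in(0,1)$. Sites with $r_j<r$ exist only when $x$ lies in a fixed bounded set. By \eqref{G1}, \eqref{sums} and (T1), for $x\in\Omega$ and small $d$,
\[
\sum_{r_j<r}\TT[|G_j|+F_j]\lesssim\Gamma+r^2\omega^m\jb x^{-2m}.
\]
Now let $r_j\ge r$. The function $G_j-F_j$ is supported in $B(x_j,Cd)$. The heat kernel $\mathcal H$ satisfies
\[
\int_0^\infty\mathcal H(x,s)\,ds\le\frac C{|x|^{2m}},\quad\int_0^\infty\sup_{|z|\ge|x|/2}|\nabla\mathcal H(z,s)|\,ds\le\frac C{|x|^{2m+1}},\quad\mathcal H(x,s)\le\frac C{|x|^{2m+2}} .
\]
In the integral defining $\TT[G_j-F_j]$, replace $\mathcal H(x-z,\cdot)$ by $\mathcal H(x-x_j,\cdot)$. We estimate the error by \eqref{Fi} and \eqref{G1}, and the new integral by \eqref{G2} and $|E|\lesssim\rho_0$. This gives
\[
|\TT[G_j-F_j]|\lesssim(\ve\omega)^mr_j^{-2m}\big(d\,r^{-1}+\rho_0^{1/2}+\rho_0r^{-2}\big).
\]
Sum over $j$ using \eqref{sums}. The constants do not depend on $r$, so the lemma follows by letting first $d\to0$ and then $r\to0$.
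\end{proof}

Given an element of $\B$, let $\tilde\psi$ be the right side of \eqref{outer}. Let $\tilde\beta_i$ be the right side of \eqref{beta} with $\tilde\psi$ in place of $\psi$.

\begin{lemma}\label{lem:outer}
The functions $\tilde\psi,\tilde\beta_i$ satisfy \eqref{B3}.
\end{lemma}

\begin{proof}
Let $z=\psi+\sum_j\iota_j\TT[G_j]-V$. By \eqref{B3} and Lemmas \ref{lem:F} and \ref{lem:hom},
\begin{equation}\label{z}
|z|\le2\delta\Theta+C\Gamma\quad\text{in }\Omega .
\end{equation}
We have $|g(V+z)-g(V)|\le2|V|^{p-1}|z|+2|z|^p$. By Young's inequality, $|V|^{p-1}\Gamma\le\rho_0^{1/4}|V|^p+\rho_0^{-1/4}\Gamma^p$. Outside $\Omega$ we have $|V|\lesssim\omega^m\lesssim\Gamma$ by \eqref{scales}. Therefore, in all of $\Rn$,
\[
|\1_\Omega\,g(V+z)-g(V)|\le4\delta|V|^{p-1}\Theta+16(\delta\Theta)^p+C\rho_0^{1/4}|V|^p+C\rho_0^{-1/4}\Gamma^p .
\]
By (T1) and \eqref{sums},
\[
\TT[\Gamma^p]\le(\ve\omega)^{m+2}\sum_j(-\Delta)^{-1}(\ell+r_j)^{-n-2}\lesssim\rho_0^2\sum_j\frac{(\ve\omega)^m}{(\ell+r_j)^{2m}}\lesssim\rho_0^2(\Gamma+\Theta).
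\]
With \eqref{Vbound} and \eqref{Theta} we get $|\tilde\psi-\TT[g(V)]|\le(\frac\delta2+C\rho_0^{1/4})\Theta+C\rho_0^{7/4}\Gamma$. This implies the first bound in \eqref{B3}. Then \eqref{G1}, \eqref{sums} and \eqref{scales} give $|\tilde\beta_i|\le C\omega^m+\rho_0^{3/2}\Pi\le\rho_0\Pi$.
\end{proof}

\section{Orthogonal equations}\label{sec:orth}

By \eqref{Ri}, the conditions \eqref{orth} are equivalent to
\begin{equation}\label{ode}
\dot\xi_j=-\lambda_j^{-1}(c_{j1},\dots,c_{jn}),\qquad\mu_j\dot\mu_j=\gamma(\mu_j\mu_{j'})^m\1_{\{t\le s_j\}}+R_j\qquad(t\le T_j).
\end{equation}
When $R_j=0$, the equations for the scales are solved by $\mu_j=\mu_{0j}$. To perturb this solution, we integrate the centers and the difference of the squared scales of a pair from $-\infty$, and we prescribe the scale of the carrier at the switching time.

Let an element of $\B$ be given. For every $j$, and for every carrier $i$, define
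\begin{align*}
\tilde\xi_j(t)&=x_j-\int_{-\infty}^t\lambda_j^{-1}(c_{j1},\dots,c_{jn})\,ds&&(t\le T_j),\\
\chi_i(t)&=\Big(1+\frac2{\mu_i(t)^2}\int_{-\infty}^t(R_{i'}-R_i)\,ds\Big)^{1/2}&&(t\le s_i),\\
\tilde\mu_i(t)^{2-2m}&=1+(2m-2)\int_t^{s_i}\big(\gamma\chi_i^m\1_{\{s\le s_i\}}+\mu_i^{-2m}R_i\big)\,ds&&(t\le T_i),\\
\tilde\mu_{i'}(t)&=\chi_i(t)\tilde\mu_i(t)&&(t\le s_i).
\end{align*}
We extend $\tilde\mu_j,\tilde\xi_j$ as constants to $[T_j,0]$.

\begin{lemma}\label{lem:ode}
The functions $\tilde\mu_j,\tilde\xi_j$ are well defined and satisfy \eqref{B1}. If $(\tilde\mu_j,\tilde\xi_j)=(\mu_j,\xi_j)$ for all $j$, then \eqref{ode} holds.
\end{lemma}

\begin{proof}
Recall that $\omega^{2m-2}=(1-t)^{-1}$, that $|E|\lesssim\rho_0$, and that $\omega\approx1$ for $t\ge\inf E$. Hence
\[
\int_{-\infty}^t\sigma\omega^{2m-2+\alpha}\,ds\lesssim\rho_0\omega(t)^\alpha\quad(\alpha=1,2),\qquad\Big|\int_t^{s_i}\sigma\,ds\Big|\lesssim\rho_0(1-t).
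\]
Lemma \ref{lem:h} and $\rho^{2m}\approx\ve^2\omega^{2m}$ now give
\[
|\tilde\xi_j-x_j|\lesssim\rho_0\ve\omega,\qquad\chi_i=1+O(\rho_0),\qquad\tilde\mu_i^{2-2m}=\mu_{0i}^{2-2m}+O(\rho_0(1-t)).
\]
So $\tilde\mu_j=\mu_{0j}(1+O(\rho_0))$ for all $j$. Next, $|\dot\chi_i|\lesssim\rho_0|\dot\mu_i|/\omega+\omega^{2m-2}\lesssim\omega^{2m-2}$. Differentiating the definitions, we obtain $|\dot{\tilde\mu}_j|+\ve^{-1}|\dot{\tilde\xi}_j|\lesssim\omega^{2m-1}$. This proves \eqref{B1}.

At a fixed point $\mu_{i'}=\chi_i\mu_i$. The derivative of the third formula is then \eqref{ode} for $\mu_i$. The second formula becomes $\mu_{i'}^2-\mu_i^2=2\int_{-\infty}^t(R_{i'}-R_i)$, which gives \eqref{ode} for $\mu_{i'}$.
\end{proof}

\section{The Schauder fixed point argument}\label{sec:fixed}

It remains to define $\tilde v_i$. In this definition $\lambda_i,a_i,h_i,\eta_i,c_{i0},\hat G_i$ are those of the given element of $\B$. For $t\le T_i$, let $\tilde\phi_i^\perp$ be the solution given by Lemma \ref{lem:linear} for the forcing term $h_i+\eta_i\,a_i\cdot DZ_0$. The lemma applies by \eqref{abound}. With $\tau=-\int_t^{T_i}\lambda_i^{-2}$, put
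\[
\tilde\eta_i=-\kappa_ie^{e_0\tau}-\int_\tau^0e^{e_0(\tau-\tau')}c_{i0}\,d\tau',\qquad\tilde v_i=U+\tilde\phi_i^\perp+\tilde\eta_iZ_0 .
\]
For $t\ge T_i$, continue $\tilde v_i$ as the bounded solution of $\lambda_i^2\partial_t\tilde v_i=\Delta\tilde v_i+\hat G_i$.

\begin{lemma}\label{lem:v}
The function $\tilde v_i$ satisfies \eqref{B2}.
\end{lemma}

\begin{proof}
Lemmas \ref{lem:h} and \ref{lem:linear} give $\|\tilde\phi_i^\perp\|_m\lesssim\rho^{m+2}$, because $\rho$ is increasing. Since $0\le\partial_\tau\log\rho\lesssim\ve^2$, we have $\rho(T_i)^{m+1}e^{e_0\tau}\le\rho^{m+1}$, and the integral in $\tilde\eta_i$ is $O(\rho^{2m})$. As $2m\ge m+2$,
\begin{equation}\label{vT}
\tilde v_i=U-\kappa_ie^{e_0\tau}Z_0+O(\rho^{m+2}Y)\quad\text{for }t\le T_i .
\end{equation}
Thus $|\tilde v_i-U|\le(\frac12\rho^{m+1}+C\rho^{m+2})Y$, which is the first part of \eqref{B2}.

For the second part, note that $\rho_0^{m+2}=o(\theta)$ and $\theta=o(\kappa_i)$. Since $U/Y\to0$ at infinity and $Z_0>0$, we have $U\le\frac12Y+CZ_0$. Hence $\theta U\le\frac\theta2Y+\kappa_iZ_0$. Also $\kappa_iZ_0\le U$. So \eqref{vT} gives
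\[
-\theta Y\le\tilde v_i(T_i)\le(1-\theta)U+\theta Y=S_i(T_i).
\]
Write $S_i=\vartheta(t)U+\theta Y$. As $\vartheta+\theta\le1$, convexity gives $S_i^p\le\vartheta U^p+\theta Y^p$. Moreover $\lambda_i^2|\dot\vartheta|U\lesssim\rho_0^{2m-1}Y^p$. By \eqref{barrier},
\[
\lambda_i^2\partial_tS_i-\Delta S_i\ge S_i^p+\big((m^2-1)\theta-C\rho_0^{2m-1}\big)Y^p\ge S_i^p+\theta Y^p,
\]
where we used $2m-1\ge m+\frac32$. On the support of $\hat G_i$ we have $\jb y\lesssim\rho_0^{-1}$ and $S_i+\rho_0^{2m}\lesssim U$. There, by \eqref{B2} and Lemma \ref{lem:G},
\[
|\hat G_i|\le(S_i+C\rho_0^{2m})^p\le S_i^p+C\rho_0^{2m}U^{p-1}\le S_i^p+C\rho_0^{m+2}Y^p .
\]
The maximum principle now gives $|\tilde v_i|\le S_i$ for $t\ge T_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
$\bullet$ \emph{Existence.} By Lemmas \ref{lem:outer}, \ref{lem:ode} and \ref{lem:v}, the map
\[
((\mu_i,\xi_i,v_i,\beta_i)_i,\psi)\longmapsto((\tilde\mu_i,\tilde\xi_i,\tilde v_i,\tilde\beta_i)_i,\tilde\psi)
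\]
sends $\B$ into itself. Fix $d$ and give $\B$ the topology of locally uniform convergence. The new parameters are uniformly Lipschitz. The functions $\tilde v_i$, $\tilde\psi$ and $\TT[G_j]$ are locally uniformly bounded, and they solve parabolic equations whose coefficients and right sides are locally uniformly bounded. So they are locally equicontinuous, and the image of the map is relatively compact.

To check continuity, let a sequence converge in $\B$. Then $G_i$, $\hat G_i$ and $h_i$ converge almost everywhere, and $a_i$ converges weakly-$*$. The pairings $(\phi_i,Z_k)$ and $(\phi_i,D_j^*Z_k)$ converge locally uniformly, so $c_{ik}$ and $R_i$ converge weakly-$*$. The bounds above provide integrable majorants, so all the integral formulas pass to the limit. Every limit point of $\tilde\phi_i^\perp$ solves the limiting linear problem, and this solution is unique by Lemma \ref{lem:linear}. Hence the map is continuous, and it has a fixed point by the Schauder--Tychonoff theorem.

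At the fixed point \eqref{outer}--\eqref{orth} hold, and therefore so does \eqref{inner}. By \eqref{B2} we have $|w_i|\lesssim r_i^{-m}$, so $w_i=\TT[G_i]$ by (T3). Let $u=\psi+\sum\iota_iw_i$. In $B_i$ we have $u=\iota_i(w_i+b_i)$. Either $g$ is odd or all signs are positive, so $\iota_iG_i=\1_{B_i}g(u)$. Adding the equations, we find $u=\TT[g(u)]$. If $f\ge0$, this formula shows that $u>0$. In both cases $u$ is bounded on compact time intervals, and is a classical solution of \eqref{eq} for $t\le0$.

$\bullet$ \emph{Approximation in $L^q$.} By \eqref{z} and Lemma \ref{lem:G},
\begin{equation}\label{uV}
|u-V|\le2\delta\Theta+C\Gamma\ \text{ in }\Omega,\qquad|u|+|V|\lesssim U_i\ \text{ in }B_i .
\end{equation}
So $|u-V|\le2\delta\Theta+C\max_iU_i$ everywhere. We may assume $\frac n{n-2}<q<p$. Then
\[
\int\max_iU_i^q\,dx\lesssim N\ve^{n-mq}\approx\ve^{m(p-q)}\to0 .
\]

$\bullet$ \emph{Approximation at $t=0$.} On $[t_1,0]$ we have $t\ge T_i+\rho_0$ for all $i$, so $|v_i|\le\theta Y$. Let $r_*(x)=\min_jr_j$. From \eqref{uV}, $|b_i|\lesssim\Pi$ and $\ve^md^{-2m}\approx d^2$ we obtain, on $[t_1,0]$,
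\begin{equation}\label{late}
|u|\lesssim1+\rho_0^mr_*^{-m}\ \text{ everywhere},\qquad|u-V|\le2\delta\Theta+Cd^2\ \text{ where }r_*\gtrsim d .
\end{equation}
We claim that $A=\sup_{t_1<t\le0}(t-t_1)^{m/2}\|u(t)\|_{L^\infty}$ stays bounded as $d\to0$. If not, choose $(\bar x,\bar t)$ with $(\bar t-t_1)^{m/2}|u(\bar x,\bar t)|\ge A/2$, and let $r=|u(\bar x,\bar t)|^{-1/m}$. Along a subsequence $r^2=o(\bar t-t_1)$. Then $|u|\le Cr^{-m}$ for $\bar t-r^2\le t\le\bar t$. By the gradient estimate, $|u(\bar t)|\ge\frac12r^{-m}$ in a ball $B(\bar x,c'r)$. This ball contains a point with $r_*\gtrsim\min(r,d)$. At that point \eqref{late} gives $r^{-m}\lesssim1+\rho_0^mr^{-m}$, which contradicts $r\to0$.

It follows that $u$ and $\nabla u$ are bounded on $[t_1/2,0]$, uniformly in $d$. Every point is within distance $Cd$ of a point with $r_*\gtrsim d$. Outside a fixed ball we have $\Gamma\lesssim\ve^m\Theta$. So \eqref{uV} and \eqref{late} give $|u-V|\le3\delta\Theta\le1$ on $\Rn\times[t_1/2,0]$ for small $d$. On this set $u-V$ solves a linear heat equation whose potential is bounded in terms of $V$ alone. Interior estimates yield
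\[
\|u(0)-V(0)\|_{m+2}+\|\nabla u(0)-\nabla V(0)\|_{m+2}\le C_V\delta,
\]
with $C_V$ independent of $\delta$. We choose first $\delta$ and then $d$ small, and obtain the estimate in the proposition.

$\bullet$ \emph{Convergence in $\dot H^1$ as $t\to-\infty$.} Now $d$ is fixed and constants may depend on it. By \eqref{B1}, $\lambda_i\approx|t|^{-1/(n-4)}$ and $\xi_i\to x_i$. For very negative $t$, (T3) gives
\[
u-\sum_i\iota_iU_i=\TT[\mathcal E],\qquad\mathcal E=\1_\Omega\,g(u)+\sum_i\iota_i(G_i-U_i^p-\partial_tU_i).
\]
By \eqref{uV}, \eqref{B1} and \eqref{B2},
\begin{gather*}
\1_\Omega|g(u)|+\1_{\Rn\setminus B_i}U_i^p\le C\omega\jb x^{-(m+2)p},\qquad|\partial_tU_i|\le C\omega^{2m-2}U_i\le C\omega\,r_i^{-m}\jb x^{-m},\\
|G_i-U_i^p|\le CU_i^{p-1}(\rho^{m+1}\lambda_i^{-m}+\Pi)\le C\omega\,r_i^{-2}\quad\text{in }B_i .
\end{gather*}
Thus $|\mathcal E|\le\omega(t)\mathcal E_0(x)$, where $\mathcal E_0\in L^{\frac{2n}{n+2}}$ because $m>2$. Then $|\nabla\TT[\mathcal E]|\le C\omega\,|x|^{1-n}*\mathcal E_0$. By the Hardy--Littlewood--Sobolev inequality, $\|\nabla\TT[\mathcal E](t)\|_{L^2}\le C\omega(t)\to0$. This proves \eqref{multi}.
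\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Suppose that positive solutions converge to $v$ in $L^1_{loc}$. For $0\le\zeta\in C_c^\infty$, Fatou's lemma gives $\int v^p\zeta\le-\int v(\zeta_t+\Delta\zeta)$. So $v$ is a supersolution.

Conversely, let $v$ be a supersolution and let $\epsilon\in(0,1)$. Test the inequality with translates of $\zeta^{2p/(p-1)}$, where $\zeta$ is a fixed cut-off function, and use H\"older's inequality. This bounds the integral of $v^p$ over any unit cylinder contained in $\{t\le T-\epsilon\}$ by a constant depending only on $n$ and $\epsilon$. Let $v_1$ be the convolution of $v$ with a mollifier supported in $\{|x|<\epsilon,\ \epsilon<t<2\epsilon\}$. Then $v_1$ and its derivatives are bounded on $\Rn\times(-\infty,T)$. By Jensen's inequality $v_1$ is a supersolution, and $v_1\to v$ in $L^p_{loc}$ as $\epsilon\to0$.

Let $\zeta_1(t)$ be smooth and nondecreasing, equal to $0$ for $t\le-2/\epsilon$ and to $1-\epsilon$ for $t\ge-1/\epsilon$. Then $v_2=\zeta_1v_1$ is a supersolution, and it suffices to approximate $v_2$ on a given compact set. Translate time so that this set lies in $\{t<0\}$ and $T>0$. Take a cut-off function $0\le\zeta_2\le1$ with compact support in $\{t<0\}$, and put
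\[
f=\zeta_2\,(\partial_tv_2-\Delta v_2-v_2^p)\ge0 .
\]
Let $V$ solve $V_t=\Delta V+V^p+f$ with $V=0$ for very negative $t$. By comparison, $V$ exists for $t\le0$ and $0\le V\le v_2$. Moreover $(\partial_t-\Delta-C)(v_2-V)\le C(1-\zeta_2)$, and $v_2-V$ vanishes before a fixed time. So $V\to v_2$ in $L^q_{loc}$ as $\zeta_2\uparrow1$.

Now apply Proposition \ref{prop} with $\delta_0\le\epsilon$. We obtain a positive multi-bubble solution $u$, as close to $V$ as we wish, with
\[
u(0)\le(1-\epsilon)v_1(0)+\epsilon Y .
\]
By \eqref{barrier} and convexity, $(1-\epsilon)v_1+\epsilon Y$ is a bounded supersolution. Hence $u$ extends to $\Rn\times(-\infty,T)$.

(2) It suffices to approximate $V\in C_c^\infty(\mathbb R^{n+1})$, and we may assume that its support lies in $\{t<-1\}$. Proposition \ref{prop} with $\delta_0\le1$ gives a multi-bubble solution that is close to $V$ for $t\le0$ and satisfies $|u(0)|\le\delta_0Y$. Since $\delta_0Y$ is a supersolution, $u$ is eternal and $|u-V|=|u|\le\delta_0$ for $t\ge0$.
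\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Let $\zeta_s\ge0$ be smooth, supported in $[-2s,-s]$, with integral one. Let $V$ be the solution with source $f=\zeta_s(t)u_0(x)$ that vanishes for $t\le-2s$. For small $s$ it exists up to $t=0$, and is bounded in $L^2\cap L^\infty$ uniformly in $s$. By Duhamel's formula,
\[
V(0)=\int\zeta_s(t)e^{-t\Delta}u_0\,dt+O(s^{1/2})\longrightarrow u_0\quad\text{in }H^1\cap L^\infty\quad\text{as }s\to0 .
\]
If $u_0\ge0$, then $f\ge0$. Since $\jb x^{-m-2}\in L^2$, the theorem follows from Proposition \ref{prop}.
\end{proof}

\appendix
\section{Forward behavior of the bubble towers}

Here we prove Theorem \ref{thm:tower}. Constants depend only on $u^*$, and $B_R=B(0,R)$. After decreasing $t_0\le-2$, \eqref{tower} gives, for $t\le t_0$,
\begin{equation}\label{ustar}
\tfrac12U\le u^*\le C|x|^{-m}\jb x^{-m},\qquad u^*\le|t|^C,\qquad p(u^*)^{p-1}\ge pU^{p-1}-\tfrac{e_0}2 .
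\end{equation}
For $s<t_0$ and $\kappa\ge0$, let $u^{s,\kappa}$ be the solution with initial value $\kappa u^*(s)$ at time $s$. It is radial and increasing in $\kappa$. On compact intervals of existence it depends continuously on $\kappa$ in the norm $\|\cdot\|_{2m}$.

\begin{lemma}\label{lem:A}
For every $c>0$ there are $R,C>1$ with the following property. Let $s<t_1\le t_0$. Suppose that $u=u^{s,\kappa}$ satisfies $u\le2u^*$ and $\|u-u^*\|_{L^1(B_{R+1})}\le\eta e^{2c(t-t_1)}$ on $[s,t_1]$. Then
\[
|u-u^*|\le C\eta|t_1|^Ce^{c(t-t_1)}U\quad\text{on }\Rn\times[s,t_1].
\]
\end{lemma}

\begin{proof}
The hypothesis at $t=s$ gives $|\kappa-1|\le C\eta e^{2c(s-t_1)}$. The function $w=|u-u^*|$ satisfies $w_t\le\Delta w+p(2u^*)^{p-1}w$. Choose $R$ so that this potential is at most $c$ outside $B_R$. It is at most $|t|^C$ everywhere. Apply the local maximum estimate on cylinders of radius $|t|^{-C}$, cut off at time $s$ if necessary. In $\overline B_R$ this gives
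\[
w\le C\eta|t|^Ce^{2c(t-t_1)}\le C\eta|t_1|^Ce^{c(t-t_1)} .
\]
Outside $B_R$, compare $w$ with a multiple of the supersolution $e^{c(t-t_1)}|x|^{-2m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
$\bullet$ \emph{The eternal tower.} Let $Y_0=|x|^{-m}$, so that $-\Delta Y_0=m^2Y_0^p$. By \eqref{ustar} there is $c_0>0$ with $c_0u^*\le(m^2-1)Y_0^p$. By convexity,
\begin{equation}\label{conv}
(1-\theta(t))u^*+\theta(t)Y_0\quad\text{is a supersolution as long as }\dot\theta=c_0\theta\text{ and }0<\theta\le1 .
\end{equation}
Note that $U(\mathbf e_1)=(n(n-2)/4)^{m/2}>2^m$. So $\sup|x|^mu^*(t_0)>2^{m/2}$, and for each $s$ there is $\kappa\in(0,1)$ such that $u=u^{s,\kappa}$ satisfies $\sup|x|^mu(t_0)=2^{m/2}$. By comparison, the inequality $u(t)\le Y_0$ then holds for no $t\in[s,t_0]$.

Let $w=u^*-u\ge0$ and $s\le t\le t_0-1$. Take $R_1$ such that $u^*\le Y_0$ outside $B_{R_1}$, and put
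\[
\theta_0=\frac{\inf_{B_{R_1}}w(t+1)}{\|u^*(t+1)\|_{L^\infty}}\le1 .
\]
Then $u\le(1-\theta_0)u^*+\theta_0Y_0$ at time $t+1$. By \eqref{conv} we must have $\theta_0e^{c_0(t_0-t-1)}<1$, since otherwise $u\le Y_0$ at some time before or at $t_0$. On the other hand, $w$ is a supersolution of the heat equation. So $\inf_{B_{R_1}}w(t+1)\ge C_R^{-1}\|w(t)\|_{L^1(B_{R+1})}$ for any fixed $R$. It follows that
\[
\|w(t)\|_{L^1(B_{R+1})}\le C_R|t|^Ce^{c_0t}\le C_Re^{c_0t/2}.
\]
The same bound is trivial on $[t_0-1,t_0]$. Lemma \ref{lem:A} gives $w\le Ce^{c_0t/4}U$, uniformly in $s$. Along a sequence $s\to-\infty$ we obtain a positive ancient solution $u^-\le u^*$ that satisfies this bound and $u^-(t_0)\le2^{m/2}Y_0$.

Since $u^-(t_0)$ is bounded, $u^-(t_0)\le2^m(\epsilon^2+|x|^2)^{-m/2}$ for some $\epsilon>0$. The right side is a stationary supersolution by \eqref{barrier}, because $(2^m)^{p-1}=4\le m^2$. The solution starting from it decreases, uniformly, to a nonnegative steady state below $2^mY_0$. This steady state is zero, as $U(\mathbf e_1)>2^m$ excludes every radial bubble. Hence $u^-$ is eternal and tends to zero.

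$\bullet$ \emph{The tower that blows up.} Let $s<t_1<t_0$. Let $\kappa>1$ be the largest number for which $u=u^{s,\kappa}$ exists and satisfies $u\le2u^*$ on $[s,t_1]$. By continuous dependence, $\sup u/u^*=2$ on $\Rn\times[s,t_1]$. By convexity and \eqref{ustar}, the function $\eta(t)=(u-u^*,Z_0)\ge0$ satisfies
\begin{equation}\label{growth}
\dot\eta\ge\tfrac{e_0}2\eta .
\end{equation}
So $\eta(t)\le\eta(t_1)e^{e_0(t-t_1)/2}$, and Lemma \ref{lem:A} gives
\[
0\le u-u^*\le C\eta(t_1)|t_1|^Ce^{e_0(t-t_1)/4}U .
\]
Since $\sup u/u^*=2$, we deduce $C^{-1}|t_1|^{-C}\le\eta(t_1)\le C$, with $C$ independent of $s$ and $t_1$. Along a sequence $s\to-\infty$ we obtain an ancient solution $u^+\ge u^*$ with the same bounds.

Suppose that $u^+$ does not blow up. Then \eqref{growth} holds up to $t_0$, so
\[
(u^+(t_0),Z_0)\ge C^{-1}|t_1|^{-C}e^{e_0(t_0-t_1)/2}.
\]
We conclude with Kaplan's argument \cite{K}. Since $\Delta Z_0\ge-CZ_0$, Jensen's inequality shows that $I=(u^+,Z_0)$ satisfies $\dot I\ge C^{-1}I^p-CI$. If $t_1$ is very negative, $I(t_0)$ is so large that $I$ becomes infinite in finite time. This is a contradiction, so $u^+$ blows up. The blow-up is of type I by \cite[Theorem 1.1]{WW}.

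Finally, the bounds on $\nabla(u^\pm-u^*)$ follow from those on $u^\pm-u^*$ by interior estimates, after decreasing $c$, because the potential is at most $|t|^C$.
\end{proof}

\end{document}
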